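\documentclass[a4paper,11pt,fleqn]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thm_example}}
\newtheorem*{thmB}{Theorem~\ref{thm_all_slopes}}
\newtheorem*{thmC}{Theorem~\ref{thm_correspondence}}
\newtheorem*{thmD}{Theorem~\ref{thm_not_standard}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\QQQ}{\mathfrak{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}

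\title{Kodaira Fibrations of Slope $17/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Kodaira fibration is a non-isotrivial holomorphic submersion of a compact complex surface onto a curve. Its slope $c_1^2/c_2$ lies strictly between $2$ and $3$, and C.~LeBrun asked which values occur. The largest value in the literature is $8/3$, found by F.~Catanese and S.~Rollenske. We construct Kodaira fibrations of slope $17/6$. More precisely, for $g=9$ and for each $g\geq 23$, every rational number in $(2,17/6]$ is the slope of a Kodaira fibration with fibres of genus $g$. The surfaces are branched coverings of products of curves. Their branch locus comes from a Hecke correspondence of bidegree $(5,5)$ between two Shimura curves of genus $2$ attached to the field $\QQ(\cos(\pi/10))$, and the main point is that this correspondence has no singularities. We also obtain an explicit double \'etale Kodaira fibration that is not standard.
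\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a compact complex surface and $B$ a compact Riemann surface. A \textbf{Kodaira fibration} is a holomorphic submersion $f:S\to B$ with connected fibres which is not a holomorphic fibre bundle. The first examples are due to K.~Kodaira \cite{Kod67}, M.~Atiyah \cite{Ati69} and F.~Hirzebruch \cite{Hir69}. They show that the total space of a surface bundle over a surface can have nonzero signature. The size of the signature $\frac13(c_1^2-2c_2)$ relative to the Euler characteristic $c_2$ is measured by the \textbf{slope}
$$\nu(S):=c_1^2(S)/c_2(S).$$
One always has $2<\nu(S)<3$, where the strict upper bound is a theorem of K.~Liu \cite{Liu96}. C.~LeBrun posed the problem of determining the slopes of Kodaira fibrations (see \cite{CR09}, Section~1, and \cite{Cat17}, Section~1.3). Recently Y.~Lin \cite{Lin26} as well as P.~T.~Ho and S.-K.~Yeung \cite{HY26} proved that $\nu(S)\leq 3-\varepsilon$ for a small absolute constant $\varepsilon>0$. We are concerned with the other half of the problem, the existence of large slopes. The classical examples have $\nu\leq 7/3$. F.~Catanese and S.~Rollenske reached $\nu=8/3$ in \cite{CR09}, and this is still the record quoted in \cite{Lin26} and \cite{HY26}.

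\paragraph{Double \'etale Kodaira fibrations.} Let $B$ and $F$ be curves of genus at least $2$. We call a curve $D\subset B\times F$ \textbf{double \'etale} if it is smooth and both of its projections are unramified. Coverings of $B\times F$ branched along such a curve give the \textbf{double \'etale Kodaira fibrations} of \cite{CR09}. If $D$ has degree $m$ over $B$ and all ramification indices over $D$ equal $r$, then the slope is
$$2+\frac{\alpha\,(1-1/r^2)}{2+\alpha\,(1-1/r)},\qquad\text{where}\quad \alpha:=\frac{m}{g(F)-1}.$$
So one has to move many points on a curve of small genus without letting them collide. The slope $8/3$ comes from three automorphisms of a curve of genus $2$ whose graphs are disjoint, that is, from $\alpha=3$ and $r=3$. A double \'etale Kodaira fibration is called \textbf{standard} if its branch curve becomes a union of graphs of automorphisms after pulling back by unramified Galois coverings $C\to B$ and $C\to F$. Two questions are left open in \cite{CR09}:
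\begin{itemize}
\item[(1)] Which slopes greater than $8/3$ occur?
\item[(2)] Can one exhibit a double \'etale Kodaira fibration that is not standard?
\end{itemize}
The second one goes back to a remark of J.~Koll\'ar and is taken up again in \cite{LLR20}, Remark~2.4, and in \cite{CP19}, Section~3.1.

\paragraph{Statement of main results.} Our basic example is the following.

\begin{thmA} There is a double \'etale Kodaira fibration $S\to B$ with fibres of genus $9$ and base of genus $406$ such that
$$c_1^2(S)=36720,\qquad c_2(S)=12960,\qquad \nu(S)=\frac{17}{6}.$$
\end{thmA}

The same slope is reached for almost every genus of the fibre, and so are all smaller ones.

\begin{thmB} Let $g\in\{9,10\}$, or let $g\geq 15$ and $g\neq 22$. Then every rational number $\nu$ with $2<\nu\leq 17/6$ is the slope of a Kodaira fibration with fibres of genus $g$.
\end{thmB}

Both results rest on a double \'etale curve with $\alpha=5$.

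\begin{thmC} There are curves $B_0$ and $F$ of genus $2$ and a smooth connected curve $D_0\subset B_0\times F$ which is unramified of degree $5$ over both factors.
\end{thmC}

This curve also answers question (2).

\begin{thmD} The Kodaira fibration of Theorem~\ref{thm_example} is not standard.
\end{thmD}

We prove no upper bound for the slope of an arbitrary Kodaira fibration. By Theorem~\ref{thm_not_standard}, our example also says nothing about the maximal number of \emph{automorphisms} with disjoint graphs (\cite{CR09}, Question~B).

\paragraph{The Hecke correspondence.} The curves $B_0$ and $F$ are Shimura curves attached to the quartic field $K=\QQ(\cos(\pi/10))$, and $D_0$ is the Hecke correspondence for the prime $\pp$ above $2$, which has norm $4$. Such a correspondence is unramified over both factors, but its image in the product usually has double points. A double point yields an elliptic element whose trace lies in $\pp^{-1}$ and has all its conjugates in $[-2,2]$. It turns out that only eight non-integral numbers have these properties. All eight are congruent to $\pm1$ modulo the prime $\qq$ above $5$. A level structure at $\qq$ forces every trace to be congruent to $2$ and thus excludes them. Integral traces are excluded by the local structure of the quaternion algebra at $\qq$. The level structure has index only $3$, and this keeps the genus down to $2$. Every calculation can be done by hand.

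\paragraph{Comparison to earlier constructions.} The passage from a double \'etale curve to a Kodaira fibration and the formulas for the Chern numbers are due to F.~Catanese and S.~Rollenske (\cite{CR09}, Sections~3 and 4). The degree of the necessary base change was studied by J.~A.~Lee, M.~L\"onne and S.~Rollenske in \cite{LLR20}. We include short proofs of what we need from these papers. Groups acting on the product of the upper half plane and a tree, as ours does, are central to Y.~Ihara's work on Shimura curves (see \cite{Iha99}). In \cite{ACG12}, P.~Autissier, A.~Chambert-Loir and C.~Gasbarri use Hecke correspondences as curves of large canonical degree in products of Shimura curves. That Hecke correspondences do not come from a common quotient of the two curves, which is the reason behind Theorem~\ref{thm_not_standard}, is well known (see \cite{Moc98}). The new ingredient here is Theorem~\ref{thm_correspondence}.

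\paragraph{Structure of the paper.} Section~\ref{sec_background} states the standard results that we use. Section~\ref{sec_field} contains two calculations in the field $K$. The correspondence $D_0$ is constructed in Section~\ref{sec_hecke} and the Kodaira fibrations in Section~\ref{sec_calculations}. In Section~\ref{sec_standard} we return to question (2).

\section{Background} \label{sec_background}

Curves are compact and complex. Base curves, fibres and coverings are connected, whereas a curve inside a surface may have several components. The upper half plane $\HH$ carries the metric of curvature $-1$.

\subsection{Smooth Fibrations}

Let $f:S\to B$ be a holomorphic submersion of a compact surface with fibres of genus $g\geq2$ and base of genus $b\geq 2$. Let $\omega_{S/B}=\omega_S-f^*\omega_B$ be the \textbf{relative canonical class}. Then
\begin{equation}\label{eq_chern}
c_2(S)=(2g-2)(2b-2),\qquad c_1^2(S)=2c_2(S)+\omega_{S/B}^2 .
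\end{equation}
A curve of genus $g\geq 2$ has finitely many automorphisms. If $f$ is a holomorphic fibre bundle, it therefore becomes a product after a finite unramified base change, and $\omega_{S/B}^2=0$. Hence $f$ is a Kodaira fibration as soon as $\nu(S)>2$.

\subsection{Branched Coverings of Curves}

Over a curve of positive genus, parity is the only obstruction to prescribing the ramification of a covering.

\begin{thm}\label{thm_hurwitz} (\textbf{Husemoller}, \cite{Hus62}; see also \cite{EKS84}) Let $F$ be a curve of genus at least $1$, let $y_1,\dots,y_m\in F$ be distinct, and choose a partition of $d$ for each $y_j$. Let $N$ be the total number of parts. If $md-N$ is even, there is a connected covering $Y\to F$ of degree $d$, unramified away from the $y_j$, whose ramification indices over each $y_j$ form the chosen partition.
\end{thm}

\subsection{Quaternion Algebras} \label{sec_quaternion}

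The facts in this subsection can be found in \cite{Vig80} and \cite{Voi21}. Let $K$ be a totally real field of degree $n$. Every finite set of places of $K$ of even cardinality is the ramification set of a quaternion algebra $A$ over $K$. We write $\tr$ for the reduced trace and use a superscript $1$ for the elements of reduced norm $1$. Every $x\in A^1$ satisfies $x^2-\tr(x)x+1=0$. At a ramified real place $x$ is a unit Hamilton quaternion, so the corresponding conjugate of $\tr(x)$ lies in $[-2,2]$.

Assume that $A$ is a division algebra which is split at exactly one real place. This place embeds $A^1$ into $\SL_2(\RR)$. By \textbf{strong approximation}, $A^1$ is dense in the group of finite adeles of $A$ of reduced norm~$1$.

\begin{thm}\label{thm_area} (\textbf{Shimizu}, \cite{Shi65}; see \cite{Voi21}, Chapters~38 and 39) For every maximal order $\MM\subset A$, the group $\MM^1/\{\pm1\}$ is a cocompact Fuchsian group and
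$$\mathrm{area}(\MM^1\backslash\HH)=2^{3-n}\,\pi\,|\zeta_K(-1)|\prod_{\rr}(\mathrm{N}(\rr)-1),$$
where $\rr$ runs over the finite primes at which $A$ is ramified.
\end{thm}

\paragraph{Ramified primes.} If $A$ is ramified at a finite prime $\qq$, then $A_\qq$ is a division algebra with a unique maximal order $\MM_\qq$. Let $\QQQ$ be the maximal ideal of $\MM_\qq$. The field $\MM_\qq/\QQQ$ is the quadratic extension of $\OK/\qq$, and the reduced trace and norm induce the trace and norm of this extension. The group $1+\QQQ$ is a pro-$\ell$ group, where $\ell$ is the residue characteristic.

\paragraph{Split primes.} If $A$ is split at a finite prime $\pp$, we identify $A_\pp$ with $\End(K_\pp^2)$. Then $A_\pp^1$ acts on the \textbf{Bruhat--Tits tree} (\cite{Ser80}, Chapter~II.1). Its vertices $u$ are the homothety classes of lattices $L_u\subset K_\pp^2$. The neighbours of $u$ are given by the lattices strictly between $\pp L_u$ and $L_u$, so they correspond to the lines in $L_u/\pp L_u$. The stabilizer of $u$ in $A_\pp^1$ is $\SL(L_u)$, and only $\pm1$ fix all vertices.

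\section{The Field $\QQ(\cos(\pi/10))$} \label{sec_field}

From now on $K=\QQ(\theta)$ with $\theta=2\cos(\pi/10)$. This is the maximal real subfield of the cyclotomic field $\QQ(\zeta_{20})=K(i)$. After fixing notation we list the small elements of one ideal of $K$ and compute $\zeta_K(-1)$.

\subsection{The Primes above $2$ and $5$} \label{sec_primes}

The minimal polynomial of $\theta$ is $X^4-5X^2+5$, and $\OK=\ZZ[\theta]$ (\cite{Was97}, Proposition~2.16). Put $\theta_k:=2\cos(k\pi/10)$. Then
\begin{align*}
\theta_1&=\theta=1.902\ldots, & \theta_2&=\theta^2-2=\tfrac{1+\sqrt5}{2},\\
\theta_3&=\theta^3-3\theta=1.175\ldots, & \theta_4&=\theta^2-3=\tfrac{-1+\sqrt5}{2}.
\end{align*}
Since $\theta_2-\theta_4=1$, these four numbers form a $\ZZ$-basis of $\OK$. The Galois group of $K$ is cyclic. It is generated by $\sigma:\theta_k\mapsto\theta_{3k}$, that is,
$$\sigma(\theta_1)=\theta_3,\qquad \sigma(\theta_3)=-\theta_1,\qquad \sigma(\theta_2)=-\theta_4,\qquad\sigma(\theta_4)=-\theta_2 .$$

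The minimal polynomial is congruent to $X^4$ modulo $5$ and to $(X^2+X+1)^2$ modulo $2$. Therefore
\begin{align*}
(5)&=\qq^4, & \qq&=(\theta), & \OK/\qq&=\FF_5,\\
(2)&=\pp^2, & \pp&=(2,\theta^2+\theta+1), & \OK/\pp&=\FF_4 .
\end{align*}
In particular $\pp^{-1}=\frac12\pp$. The ideal $\pp$ contains $\theta_1+\theta_4=\theta^2+\theta-3$. Being Galois invariant, it also contains $\sigma(\theta_1+\theta_4)=\theta_3-\theta_2$. The group $\pp/2\OK$ has four elements and so is generated by these two. Thus
\begin{equation}\label{eq_p}
\pp=\Big\{\textstyle\sum_{k=1}^4a_k\theta_k \;\Big|\; a_k\in\ZZ,\ \ a_1\equiv a_4,\ \ a_2\equiv a_3 \pmod 2\Big\}.
\end{equation}

\subsection{Elements with Small Conjugates}

\begin{lem}\label{lem_small} Let $t\in\pp\smallsetminus2\OK$ and suppose that all conjugates of $t$ lie in $[-4,4]$. Then $t$ is Galois conjugate to $\theta_1+\theta_4$ or to $\theta_1-\theta_4$.
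\end{lem}

\begin{proof} Write $t=y+s$ with $y=a_1\theta_1+a_3\theta_3$ and
$$s=a_2\theta_2+a_4\theta_4=\frac{m+n\sqrt5}{2},\qquad m=a_2-a_4,\quad n=a_2+a_4 .$$
The conjugates of $t$ are $s\pm y$ and $\sigma(s)\pm\sigma(y)$. Hence the hypothesis reads
\begin{equation}\label{eq_box}
|s|+|y|\leq4,\qquad |\sigma(s)|+|\sigma(y)|\leq4 .
\end{equation}
Since $\sigma(\sqrt5)=-\sqrt5$, we also have
\begin{equation}\label{eq_max}
\max(|s|,|\sigma(s)|)=\tfrac12\big(|m|+|n|\sqrt5\big).
\end{equation}
By (\ref{eq_p}) and because $t\notin2\OK$, the integers $a_1$ and $a_3$ are not both even. Replacing $t$ by $\sigma(t)$ replaces $(a_1,a_3)$ by $(-a_3,a_1)$, so we may assume that $a_1>0$ and $a_3\geq0$. Now $y\leq 4$, while $3\theta_1$, $2\theta_1+\theta_3$ and $\theta_1+2\theta_3$ all exceed $4$. Two cases remain.

\medskip\noindent\textit{Case (1) $(a_1,a_3)=(1,1)$:} By (\ref{eq_p}) both $a_2$ and $a_4$ are odd. So $m/2$ and $n/2$ are integers, and their sum $a_2$ is odd. We have $y>3$ and $|\sigma(y)|=\theta_1-\theta_3>0.7$. Thus (\ref{eq_box}) gives $|s|<1$ and $|\sigma(s)|<3.3$. By (\ref{eq_max}) we get $|m/2|+|n/2|\sqrt5<3.3$, and therefore $s\in\{\pm1,\pm3,\pm\sqrt5\}$. This contradicts $|s|<1$.

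\medskip\noindent\textit{Case (2) $(a_1,a_3)=(1,0)$:} By (\ref{eq_p}) the integer $a_2$ is even and $a_4$ is odd. So $m$ and $n$ are odd and $m+n=2a_2$ is divisible by $4$. Here (\ref{eq_box}) gives $|s|<2.1$ and $|\sigma(s)|<2.9$. By (\ref{eq_max}) we get $|m|+|n|\sqrt5<5.8$, and therefore $(m,n)=\pm(-1,1)$ or $(m,n)=\pm(3,1)$. The second possibility gives $|s|>2.6$ and is excluded. The first gives $s=\pm\theta_4$.
\end{proof}

\begin{cor}\label{cor_integral} Let $\tau\in\pp^{-1}$ have all its conjugates in $[-2,2]$. If $\tau\equiv2 \pmod\qq$, then $\tau\in\OK$.
\end{cor}

\begin{proof} Otherwise Lemma~\ref{lem_small} applies to $t=2\tau$. Modulo $\qq$ we have $\theta_1\equiv0$ and $\theta_4\equiv2$, and the Galois group acts trivially on $\OK/\qq=\FF_5$. Hence $t\equiv\pm2$ and $\tau\equiv\pm1\not\equiv 2 \pmod\qq$.
\end{proof}

\subsection{The Value $\zeta_K(-1)$}

\begin{lem}\label{lem_zeta} We have $\zeta_K(-1)=2/3$. \end{lem}

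\begin{proof} The characters of $K$ are the trivial one, the quadratic character $\chi_5$ of conductor $5$, and $\chi,\overline\chi$, where $\chi$ is the even character of conductor $20$ with $\chi(3)=i$. The function $\zeta_K$ is the product of their $L$-functions. For a nontrivial even character $\psi$ of conductor $c$ one has $L(-1,\psi)=-\frac1{2c}\sum_{a=1}^c\psi(a)a^2$ (\cite{Was97}, Theorems~4.2 and 4.3). This gives
\begin{align*}
L(-1,\chi_5)&=-\tfrac1{10}(1-4-9+16)=-\tfrac25,\\
L(-1,\chi)&=-\tfrac1{40}\big((1^2+19^2-9^2-11^2)+i\,(3^2+17^2-7^2-13^2)\big)=-4-2i .
\end{align*}
Since $\zeta(-1)=-\frac1{12}$, we obtain $\zeta_K(-1)=\frac1{12}\cdot\frac25\cdot20=\frac23$.
\end{proof}

\section{A Smooth Hecke Correspondence} \label{sec_hecke}

This section is devoted to the proof of the following result.

\begin{thm}\label{thm_correspondence} There are curves $B_0$ and $F$ of genus $2$ and a smooth connected curve $D_0\subset B_0\times F$ which is unramified of degree $5$ over both factors.
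\end{thm}

Let $A$ be the quaternion algebra over $K$ that is ramified exactly at $\qq$ and at the three real places other than the given inclusion $K\subset\RR$. Fix a maximal order $\MM\subset A$ and define
$$\Lambda:=\big\{x\in A^1 \;\big|\; x\in\MM_\rr \text{ for all finite primes }\rr\neq\pp,\ \ x\equiv1 \!\!\pmod \QQQ\big\}.$$
As $-1\notin\Lambda$, this group embeds into $\PSL_2(\RR)$. It also acts on the Bruhat--Tits tree at $\pp$, in which every vertex has five neighbours. We write $\Gamma_u$ for the stabilizer of a vertex $u$ in $\Lambda$.

\subsection{Elliptic Elements}

The next proposition controls both the torsion of the groups $\Gamma_u$ and the singularities of the correspondence.

\begin{prop}\label{prop_key} If $x\in\Lambda$ fixes a point of $\HH$ and $\tr(x)\in\pp^{-1}$, then $x=1$.
\end{prop}

\begin{proof} Put $\tau=\tr(x)$. Since $x$ has a fixed point in $\HH$, we have $|\tau|\leq2$. The other three conjugates of $\tau$ lie in $[-2,2]$ because $A$ is ramified at the corresponding places. From $x\equiv1 \pmod\QQQ$ we get $\tau\equiv2\pmod\qq$. So $\tau\in\OK$ by Corollary~\ref{cor_integral}.

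As $A$ is a division algebra, $K[x]$ is a number field. The equation $x^2-\tau x+1=0$ shows that $x$ is an algebraic integer all of whose conjugates have absolute value $1$. By Kronecker's theorem $x$ has finite order. This order is a power of $5$, because $x$ lies in the pro-$5$ group $1+\QQQ$.

Suppose that $x\neq1$. Then some power $y$ of $x$ has order $5$. The field $\QQ_5$ contains a square root of $-1$, and $K(i)=\QQ(\zeta_{20})$. Hence the centre $K_\qq$ of $A_\qq$ contains a primitive fifth root of unity $\zeta$, and
$$0=y^5-1=\prod_{j=0}^4(y-\zeta^j).$$
Since $A_\qq$ is a division algebra, $y=\zeta^j$ for some $j\in\{1,2,3,4\}$. But then $y$ has reduced norm $\zeta^{2j}\neq1$, which is impossible.
\end{proof}

\subsection{The Genus of the Shimura Curves}

\begin{prop}\label{prop_genus} For every vertex $u$ the following hold.
\begin{itemize}
\item[(i)] The group $\Gamma_u$ acts freely on $\HH$, and $\Gamma_u\backslash\HH$ is a compact curve of genus~$2$.
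\item[(ii)] The group $\Gamma_u$ acts transitively on the five neighbours of $u$.
\end{itemize}
\end{prop}

\begin{proof} $(i)$ Let $\MM(u)$ be the maximal order of $A$ that equals $\End(L_u)$ at $\pp$ and agrees with $\MM$ at all other primes. By Theorem~\ref{thm_area} and Lemma~\ref{lem_zeta},
$$\mathrm{area}(\MM(u)^1\backslash\HH)=\frac\pi2\cdot\frac23\cdot(5-1)=\frac{4\pi}3 .$$
Reduction modulo $\QQQ$ maps $\MM(u)^1$ to the group of elements of norm $1$ in $\FF_{25}$, which has order $6$. The kernel is $\Gamma_u$, and $-1$ has nontrivial image. Thus $\{\pm1\}\Gamma_u$ has index $1$ or $3$ in $\MM(u)^1$, and $\Gamma_u\backslash\HH$ is compact of area $4\pi/3$ or $4\pi$.

The elements of $\Gamma_u$ have integral trace, so the action is free by Proposition~\ref{prop_key}. By the Gauss--Bonnet formula the area is $4\pi(g-1)$, where $g$ is the genus. The only possibility is $g=2$.

\medskip\noindent $(ii)$ The group $\Gamma_u$ is the intersection of $A^1$ with the compact open subgroup
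$$\SL(L_u)\times(1+\QQQ)^1\times\prod_{\rr\neq\pp,\qq}\MM_\rr^1$$
of the finite adelic group. By strong approximation it is dense in this subgroup. It therefore maps onto $\SL(L_u/\pp L_u)\cong\SL_2(\FF_4)$, which permutes the five lines of $L_u/\pp L_u$ transitively.
\end{proof}

\subsection{Smoothness}

Choose two adjacent vertices $v$ and $w$, represented by lattices with $\pp L_v\subset L_w\subset L_v$, and set
$$B_0:=\Gamma_w\backslash\HH,\qquad F:=\Gamma_v\backslash\HH,\qquad D_0:=(\Gamma_v\cap\Gamma_w)\backslash\HH .$$

\begin{proof}[Proof of Theorem~\ref{thm_correspondence}] By Proposition~\ref{prop_genus}, the curves $B_0$ and $F$ have genus $2$ and the natural maps $D_0\to B_0$ and $D_0\to F$ are unramified of degree $5$. In particular $D_0\to B_0\times F$ is an immersion. We have to show that it is injective.

Let $z,z'\in\HH$ have the same image in $B_0\times F$. Then $z'=\gamma z=\delta z$ with $\gamma\in\Gamma_w$ and $\delta\in\Gamma_v$, and the element $x=\delta^{-1}\gamma\in\Lambda$ fixes $z$. We have
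$$\gamma L_v\subset\gamma(\pp^{-1}L_w)=\pp^{-1}L_w\subset\pp^{-1}L_v .$$
Since $\delta$ preserves $L_v$, it follows that $xL_v\subset\pp^{-1}L_v$. At all other primes $x$ is integral, and so $\tr(x)\in\pp^{-1}$. Proposition~\ref{prop_key} gives $x=1$. Therefore $\gamma=\delta$ lies in $\Gamma_v\cap\Gamma_w$, and $z$ and $z'$ define the same point of $D_0$.
\end{proof}

From now on we regard $D_0$ as a curve in $B_0\times F$. Its genus is $6$.

\section{Calculations for Branched Coverings} \label{sec_calculations}

We first compute the Chern numbers of any covering branched along a pullback of $D_0$. Then we construct one such covering explicitly, and finally we vary the genus and the slope.

\subsection{The Chern Numbers} \label{sec_chern}

Let $B\to B_0$ be a finite unramified covering, let $b$ be the genus of $B$, and let $D\subset B\times F$ be the preimage of $D_0$. Then $D$ is double \'etale and has degree $5$ over $B$. Consider a connected unramified covering of $(B\times F)\smallsetminus D$ of finite degree $d$.

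Near a point of $D$ there are coordinates $(z,s)$ such that $z$ is a coordinate on $B$ and $D=\{s=0\}$. Over a small polydisc, each connected component of the covering has the form
$$(z,t)\mapsto(z,t^r),\qquad t\neq0,$$
for some $r\geq1$. Adding the points with $t=0$ gives a smooth compact surface $S$ with a finite map $S\to B\times F$. We call $S$ a \textbf{covering branched along $D$}. The local form shows that $f:S\to B$ is a submersion. It also shows that the reduced preimage of $D$ is a disjoint union of smooth curves that are unramified over $D$.

\begin{prop}\label{prop_invariants} Suppose that the fibres of $f$ are connected of genus $g$. Let $r_1,\dots,r_N$ be the ramification indices at all points of one fibre that lie over $D$. Then
$$2g-2=7d-N,\qquad \omega_{S/B}^2=(2b-2)\sum_{i=1}^N\Big(r_i-\frac1{r_i}\Big),$$
and
$$17c_2(S)-6c_1^2(S)=(2b-2)\sum_{i=1}^N\frac{(r_i-2)(r_i-3)}{r_i}.$$
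In particular, if every $r_i$ is $2$ or $3$, then $f$ is a Kodaira fibration of slope $17/6$.
\end{prop}

\begin{proof} We have $\sum_i r_i=5d$. As $F$ has genus $2$, the Riemann--Hurwitz formula yields
\begin{equation}\label{eq_genus}
2g-2=2d+\sum_i(r_i-1)=7d-N=\frac15\sum_i(7r_i-5).
\end{equation}
Let $h:S\to F$ be the second projection. Let $R$ run over the components of the reduced preimage of $D$, with ramification index $r_R$ and degree $n_R$ over $B$. Then
$$\omega_{S/B}=h^*\omega_F+\sum_R(r_R-1)R .$$
Each $R$ is unramified over both $F$ and $B$, so
$$h^*\omega_F\cdot R=2g(R)-2=n_R(2b-2).$$
Because $R\to B$ is unramified, adjunction gives $(\omega_{S/B}+R)\cdot R=0$. The curves $R$ are disjoint, and hence $R^2=-n_R(2b-2)/r_R$. Together with $(h^*\omega_F)^2=0$ this gives
$$\omega_{S/B}^2=(2b-2)\sum_Rn_R\Big(2(r_R-1)-\frac{(r_R-1)^2}{r_R}\Big)=(2b-2)\sum_i\Big(r_i-\frac1{r_i}\Big).$$
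Finally, (\ref{eq_chern}) and (\ref{eq_genus}) imply
$$17c_2(S)-6c_1^2(S)=5c_2(S)-6\omega_{S/B}^2=(2b-2)\sum_i\Big(r_i-5+\frac6{r_i}\Big),$$
which is the last formula.
\end{proof}

\subsection{An Explicit Example}

\begin{thm}\label{thm_example} There is a double \'etale Kodaira fibration $S\to B$ with fibres of genus $9$ and base of genus $406$ such that
$$c_1^2(S)=36720,\qquad c_2(S)=12960,\qquad \nu(S)=\frac{17}{6}.$$
\end{thm}

\begin{proof} We begin with the base change $B_1:=D_0\to B_0$. The preimage of $D_0$ in $B_1\times F$ has degree $5$ over $B_1$ and degree $25$ over $F$. One of its components is the graph $E_1$ of the projection $D_0\to F$, which has degrees $1$ and $5$. Let $E_2$ be the union of the remaining components. The divisor $E=2E_1+E_2$ then has degree $6$ over $B_1$ and degree $30$ over $F$.

These two degrees are the outer components of the class of $E$ in the K\"unneth decomposition
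$$H^2(B_1\times F,\ZZ)=H^2(B_1,\ZZ)\oplus\big(H^1(B_1,\ZZ)\otimes H^1(F,\ZZ)\big)\oplus H^2(F,\ZZ),$$
and both are divisible by $3$. Write the middle component as $\sum_{j=1}^4\xi_j\otimes\eta_j$, where the $\eta_j$ form a basis of $H^1(F,\ZZ)$. The classes $\xi_j$ define a homomorphism $\pi_1(B_1)\to(\ZZ/3)^4$. Its kernel has index dividing $81$. Being a surface group, the kernel has subgroups of every index, and so it contains a subgroup of index exactly $81$ in $\pi_1(B_1)$. Let $B\to B_1$ be the associated covering. The curve $B$ has genus $81\cdot5+1=406$, and the pullback of each $\xi_j$ to $B$ is divisible by $3$.

We keep the names $E_1,E_2,E$ for the pullbacks to $B\times F$. The class of $E$ is now divisible by $3$ in $H^2(B\times F,\ZZ)$. By the Lefschetz theorem on $(1,1)$-classes and the divisibility of $\mathrm{Pic}^0$, there is a line bundle $\mathcal L$ with $\mathcal L^{3}\cong\mathcal O(E)$. Taking the cube root of a section with divisor $E$ defines an unramified cyclic triple covering of the complement of $D=E_1\cup E_2$. Let $S$ be the associated covering branched along $D$.

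The multiplicities $2$ and $1$ of $E$ are prime to $3$, so $S$ is totally ramified over $D$. In particular the fibres of both $S\to B$ and $S\to F$ are connected. The second map is also a submersion, because $D$ is unramified over $F$. Proposition~\ref{prop_invariants} applies with $d=3$, $N=5$ and all $r_i=3$. It gives $g=9$ and $\omega_{S/B}^2=810\cdot5\cdot\frac83=10800$. By (\ref{eq_chern}) we get $c_2(S)=16\cdot810=12960$ and $c_1^2(S)=36720$. As the slope exceeds $2$, both projections are Kodaira fibrations.
\end{proof}

The signature of this surface is $3600$. Its second projection is a Kodaira fibration of slope $17/6$ over a curve of genus $2$, with fibres of genus $3241$.

\subsection{Other Genera and Smaller Slopes}

\begin{thm}\label{thm_all_slopes} Let $g\in\{9,10\}$, or let $g\geq 15$ and $g\neq 22$. Then every rational number $\nu$ with $2<\nu\leq 17/6$ is the slope of a Kodaira fibration with fibres of genus $g$.
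\end{thm}

For the proof we spread out a covering of a single fibre. This is the tautological construction of \cite{CR09}, Section~4, for a covering that need not be Galois. Fix a point $z_0\in B_0$ and let $P\subset F$ be the set of five points in which $D_0$ meets $\{z_0\}\times F$.

\begin{lem}\label{lem_extension} Let $Y\to F$ be a connected finite covering which is unramified outside $P$. Then there are a finite unramified covering $B\to B_0$ and a covering $S\to B\times F$ branched along $D$ whose restriction over some point of $B$ above $z_0$ is $Y\to F$.
\end{lem}

\begin{proof} The space $(B_0\times F)\smallsetminus D_0$ is a fibre bundle over $B_0$. Its fundamental group $\Pi$ therefore fits into an exact sequence
$$1\to\Phi\to\Pi\to\pi_1(B_0)\to1,\qquad \Phi=\pi_1(F\smallsetminus P).$$
Let $H\subset\Phi$ be the subgroup belonging to $Y$. It suffices to find a subgroup $\Pi'\subset\Pi$ of finite index with $\Pi'\cap\Phi=H$. Indeed, the image of $\Pi'$ in $\pi_1(B_0)$ then defines $B$, and $\Pi'$ itself defines $S$.

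Since $\Phi$ is finitely generated, $H$ contains a characteristic subgroup $\Phi_0$ of $\Phi$ of finite index. The group $G=\Phi/\Phi_0$ is finite and normal in $\Pi/\Phi_0$, so its centralizer has finite index. This centralizer is a central extension of a finite index subgroup $\Sigma\subset\pi_1(B_0)$ by the centre $Z$ of $G$. The extension class lies in $H^2(\Sigma,Z)\cong Z$, and restriction to a subgroup of index $k$ multiplies it by $k$. Thus the extension splits over a subgroup of index $|Z|$ in $\Sigma$.

We obtain a subgroup $\Sigma'\subset\Pi/\Phi_0$ that commutes with $G$ and maps isomorphically onto a subgroup of finite index in $\pi_1(B_0)$. Now let $\Pi'$ be the preimage of $(H/\Phi_0)\times\Sigma'$ in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_all_slopes}] \textit{Case (1) $\nu=17/6$:} An integer $d\geq2$ has a partition into exactly $l$ parts, each equal to $2$ or $3$, if and only if $\lceil d/3\rceil\leq l\leq\lfloor d/2\rfloor$. Choose one such partition for each of the five points of $P$. The total number $N$ of parts can be any integer from $5\lceil d/3\rceil$ to $5\lfloor d/2\rfloor$. So $7d-N$ can be any integer in the interval
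$$I_d:=\big[\,7d-5\lfloor d/2\rfloor,\ 7d-5\lceil d/3\rceil\,\big].$$
If $7d-N$ is even, then so is $5d-N$, and Theorem~\ref{thm_hurwitz} provides a covering $Y\to F$ with the chosen ramification. By Lemma~\ref{lem_extension} and Proposition~\ref{prop_invariants} we get a Kodaira fibration of slope $17/6$ with $2g-2=7d-N$.

It remains to see which even numbers lie in some $I_d$. For small $d$ we have:
\begin{center}
\begin{tabular}{|c|c||c|c|}
\hline
$d$ & $I_d$ & $d$ & $I_d$\\
\hline
$3$ & $\{16\}$ & $8$ & $[36,41]$\\
$4$ & $\{18\}$ & $9$ & $[43,48]$\\
$6$ & $[27,32]$ & $10$ & $[45,50]$\\
$7$ & $\{34\}$ & $11$ & $[52,57]$\\
\hline
\end{tabular}
\end{center}
Moreover $I_{2k}=[9k,\,9k+5\lfloor k/3\rfloor]$, and for $k\geq6$ these intervals cover all integers from $54$ on. So we reach $16$, $18$ and every even number from $28$ on except $42$. These are the numbers $2g-2$ for the genera in the statement.

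\medskip\noindent\textit{Case (2) $\nu<17/6$:} Write $\nu=2+\frac56\cdot\frac mn$ with integers $0<m<n$. Let $S\to B$ be a fibration from Case (1), with base of genus $b$. Take an unramified covering of $B$ of degree $m$, and then a double covering of it branched at $2(n-m)(2b-2)$ points. The resulting curve $B'$ has degree $2m$ over $B$, and its genus $b'$ satisfies $2b'-2=2n(2b-2)$.

The pullback $S'=S\times_BB'\to B'$ is again a submersion with fibres of genus $g$, and $\omega_{S'/B'}^2=2m\,\omega_{S/B}^2$. By (\ref{eq_chern}),
$$\nu(S')-2=\frac{2m}{2n}\,\big(\nu(S)-2\big)=\frac mn\cdot\frac56 .$$
Hence $S'\to B'$ is a Kodaira fibration of slope $\nu$.
\end{proof}

\section{Standard Fibrations Revisited} \label{sec_standard}

Finally we show that the branch curve of our example cannot be turned into a union of graphs of automorphisms.

\begin{thm}\label{thm_not_standard} The Kodaira fibration of Theorem~\ref{thm_example} is not standard.
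\end{thm}

\begin{proof} Suppose that it is. Then there are subgroups $\Gamma_1\subset\Gamma_w$ and $\Gamma_2\subset\Gamma_v$ of finite index such that every component of the preimage of $D_0$ in $(\Gamma_1\backslash\HH)\times(\Gamma_2\backslash\HH)$ projects isomorphically onto both factors.

The preimage of $D_0$ in $\HH\times\HH$ is the union of the graphs $\{(z,xz)\mid z\in\HH\}$ with $x\in\Gamma_v\Gamma_w$. They are pairwise disjoint because $D_0$ is smooth. The graph of $x$ therefore maps onto a component isomorphic to $(\Gamma_1\cap x^{-1}\Gamma_2x)\backslash\HH$. Our assumption means that
$$x\Gamma_1x^{-1}=\Gamma_2\qquad\text{for all }x\in\Gamma_v\Gamma_w .$$
Taking $x=1$ gives $\Gamma_1=\Gamma_2$. So this group fixes both $v$ and $w$, and it is normalized by both $\Gamma_v$ and $\Gamma_w$.

By Proposition~\ref{prop_genus}~(ii) and the connectedness of the tree, the group generated by $\Gamma_v$ and $\Gamma_w$ acts transitively on the edges. Hence $\Gamma_1$ fixes every vertex, and so $\Gamma_1\subset\{\pm1\}$. This is impossible for a subgroup of finite index in the infinite group $\Gamma_w$.
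\end{proof}

\section*{List of Symbols}
\addcontentsline{toc}{section}{List of Symbols}
\begin{tabular}{ll}
$\nu(S)$ & Slope $c_1^2(S)/c_2(S)$\\
$\omega_{S/B}$ & Relative canonical class, Section~\ref{sec_background}\\
$K$, $\theta_k$ & The field $\QQ(\cos(\pi/10))$ and $2\cos(k\pi/10)$, Section~\ref{sec_field}\\
$\pp$, $\qq$ & The primes of $K$ above $2$ and $5$, Section~\ref{sec_primes}\\
$A$, $\MM$ & The quaternion algebra and a maximal order, Section~\ref{sec_hecke}\\
$\QQQ$ & Maximal ideal of $\MM_\qq$, Section~\ref{sec_quaternion}\\
$\Lambda$, $\Gamma_u$ & The group of level $\QQQ$ and its vertex stabilizers, Section~\ref{sec_hecke}\\
$D_0\subset B_0\times F$ & The Hecke correspondence, Section~\ref{sec_hecke}\\
$D\subset B\times F$ & Its pullback, Section~\ref{sec_chern}\\
\end{tabular}

\end{document}
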